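\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\mm}{\mathfrak m}
\newcommand{\pp}{\mathfrak p}
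\newcommand{\wM}{\widetilde M}

\title{Finite length for $\GL_3(\Qp)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that the reduction modulo $p$ of an admissible unitary Banach space representation of $\GL_3(\Qp)$ with an infinitesimal character has finite length. We also prove that the non-Eisenstein Hecke eigenspaces in the mod $p$ automorphic forms on a definite unitary group in three variables have finite length as representations of $\GL_3(\Qp)$. There is no restriction on $p$ or on the local Galois representation.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be any prime and let $G:=\GL_3(\Qp)$. Our coefficients are a finite extension $L$ of $\Qp$, its ring of integers $\OO$, and $k=\OO/\varpi$, where $\varpi$ is a uniformizer.

\begin{thm}\label{I1}
Let $\Pi$ be an admissible unitary $L$-Banach space representation of $G$ whose locally analytic vectors have an infinitesimal character. Let $\Theta$ be an open bounded $G$-invariant lattice in $\Pi$. Then $\Theta\otimes_\OO k$ is a $G$-representation of finite length.
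\end{thm}

For absolutely irreducible admissible unitary representations of $\GL_2(\Qp)$, the finite length of the reduction is the first assertion of the main theorem of Pa\v sk\=unas \cite[Thm.~1.1]{Pas}; see \cite{CDP} for $p=2,3$. Those representations have infinitesimal characters \cite{Dos}, so Theorem \ref{I1} is the analogue of that assertion for $\GL_3(\Qp)$. By \cite{DPS}, it applies to the candidates for the $p$-adic Langlands correspondence for $G$ constructed in \cite{CEGGPS}.

Our second result is global. Let $\mathbb G$ be a definite unitary group in three variables over a totally real field $F^+$, and let $v$ be a split place with $F^+_v=\Qp$, so that $\mathbb G(F^+_v)\cong G$. Let $S(U^v,k)$ be the space of mod $p$ automorphic forms of level $U^v$ away from $v$ and infinite level at $v$. The precise setting, which is the usual one, is recalled in \S\ref{global}.

\begin{thm}\label{I2}
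Let $\mm$ be a maximal ideal of the Hecke algebra such that the global Galois representation $\bar r_\mm$ is absolutely irreducible. Then $S(U^v,k)[\mm]$ is a $G$-representation of finite length.
\end{thm}

\begin{cor}\label{I3}
The $G$-representation $S(U^v,L/\OO)_\mm$ is locally of finite length.
\end{cor}

The restriction of $\bar r_\mm$ to the decomposition group at $v$ is arbitrary, and we make no Taylor--Wiles or multiplicity one assumption.

Finite length of such eigenspaces for $\GL_n$ is conjectured by Breuil, Herzig, Hu, Morra and Schraen \cite{BHHMS1}. For $\GL_2$ over an unramified field it is proved under genericity assumptions in \cite{BHHMS1,BHHMS2,Ber}. For $\GL_2$ over any $p$-adic field with $p>2$ it is proved by Dotto, Le, Le Hung and Morra \cite{DLLM}, using work of Sorgdrager \cite{Sor1,Sor2} and Zhao \cite{Zha}; see also Timmins \cite{Tim}. We know of no published case of the conjecture with $n\ge3$.

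\subsection{The dimension of a union}
Write $\delta(\pi)$ for the Gelfand--Kirillov dimension of an admissible smooth representation $\pi$. The proof in \cite{DLLM} rests on the fact that all infinite dimensional subquotients of an eigenspace for $\GL_2$ have the same dimension, so that a single multiplicity counts them.

For $G$, a multiplicity counts the constituents of dimension $3$, but it does not see those of dimension $2$, and infinitely many of these can fit into a representation of dimension $3$. For example, let a maximal parabolic $P$ act on $k(\!(T)\!)/k[[T]]$ through a character $P\to(1+T)^{\Zp}$ which is trivial on the centre of $G$ and surjective on $P\cap\GL_3(\Zp)$. The induced representation is admissible, has dimension $3$ and trivial central character, and is of infinite length. Thus a bound on $\delta(\pi)$ does not imply finite length.

In \S\ref{nilp} we define what it means for $\pi$ to have \emph{nilpotent support}. The representations in Theorems \ref{I1} and \ref{I2} have this property. Our main result says that it excludes the phenomenon above.

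\begin{thm}\label{I4}
Let $\pi$ be an admissible smooth $k$-representation of $G$ with nilpotent support.
\begin{itemize}
\item[(i)] If $\pi$ is the union of an increasing sequence of subrepresentations $\tau_i$, then $\delta(\tau_i)=\delta(\pi)$ for all large $i$.
\item[(ii)] $\pi$ is of finite length.
\end{itemize}
\end{thm}

\subsection{A sketch of proof}
Suppose that $\delta(\pi)=3$, and that $\tau\subset\pi$ is a very large subrepresentation with $\delta(\tau)\le2$. Let $K_N$ be the principal congruence subgroup of level $p^N$. There is a large $N$ at which the growth of $\tau$ changes: $\dim\tau^{K_N}$ is of order $p^{3N}$, but $\dim\tau^{K_{N+c}}=O(p^{3N+2c})$.

At least a proportion $p^{-2c}$ of the dimension of $\tau^{K_N}$ consists of vectors fixed by the highest root group at level $p^{N-2c}$. Suppose that both simple root groups act on these vectors almost as non-trivially as their level allows, as they would on Whittaker vectors. We translate the vectors by $\diag(p^c,1,p^{-c})$ and then by root groups. A Vandermonde argument shows that the translates span a subspace of $\tau^{K_{N+c}}$ of dimension much larger than $p^{3N+2c}$, which is a contradiction.

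The main point is therefore to show that the vectors which are almost fixed by the unipotent radical of a maximal parabolic are negligible. On such vectors the Levi factor $\GL_2(\Qp)$ inherits nilpotent support. This lets us follow the characteristic cycle exactly along a path in its tree, and we gain a power of $p$.

Several of the tools have earlier sources. Reading off equations for the characteristic variety from symbols of Casimir elements at varying radii is Sorgdrager's idea \cite{Sor1}. He applies it to Hecke eigenspaces for $\GL_2$ in \cite{Sor2}, as explained in \cite{DLLM}. Our \S\S\ref{banach}--\ref{global} adapt this method, using infinitesimal characters in families as in \cite{DPS}. The exchange of root groups is modelled on the theory of Whittaker models \cite{MW}, and the walk in the tree on descent arguments in harmonic analysis \cite{DeB}.

\subsection{Organization}
In \S\ref{prelim} we collect elementary facts about invariants and filtrations. In \S\ref{nilp} we define nilpotent support and derive the equations that we need. The parabolic estimate is proved in \S\ref{parab}, and Theorem \ref{I4} in \S\ref{length}. These sections take place in characteristic $p$. Theorems \ref{I1} and \ref{I2} are deduced in \S\ref{banach} and \S\ref{global}. The appendix contains a bound for Sen weights.

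\subsection{A speculation}
The formalism of \cite[\S\S2--4]{Pas} applies to categories of locally finite representations. Corollary \ref{I3} shows that completed cohomology lies in such a category for $\GL_3(\Qp)$. We expect Theorem \ref{I4} to have an analogue for $\GL_n$ over every $p$-adic field. We do not prove this: \S\ref{parab} uses that the Levi factor is $\GL_1\times\GL_2$ over $\Qp$. Nor does our argument compute the length or identify the constituents.

\section{Notation and preliminaries}\label{prelim}

We normalize the valuation by $\val(p)=1$. Let $K=\GL_3(\Zp)$ and $K_N=1+p^NM_3(\Zp)$, and let $E_{ij}$ be the matrix units. Throughout, $\pi$ is an admissible smooth $k$-representation of $G$ and $M=\pi^\vee$ is its dual. A \emph{level} is a vector $\lambda=(\lambda_{ij})\in\RR^9$. In each argument the levels lie in a box $[-J,J]^9$, and the integer $N$ is large compared with $J$.

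\subsection{Invariants}
The map $X\mapsto1+p^NX$ identifies the additive group $p^{-J}M_3(\Zp)/p^JM_3(\Zp)$ with $K_{N-J}/K_{N+J}$. The group algebra $\mathcal A$ of this group over $k$ is commutative and acts on $\pi^{K_{N+J}}$. Put
$$T(X):=[1+p^NX]-1\in\mathcal A,\qquad T_{ij}(r):=T(p^rE_{ij}).$$
Then $gT(X)g^{-1}=T(gXg^{-1})$ for $g\in K$, and $T(X+X')\equiv T(X')$ modulo $T(X)$. For non-zero $a\in\Zp$, the element $T(aX)$ is a unit times $T(X)^{p^{\val a}}$. Also $T_{ij}(r+1)=T_{ij}(r)^p$.

For an integral level $\lambda$, let $\pi_N[\lambda]$ be the common kernel of the $T_{ij}(\lambda_{ij})$. It is the space of invariants of the group $1+\sum p^{N+\lambda_{ij}}\Zp E_{ij}$. For $\mu\in\ZZ^3$, the matrix $\diag(p^{\mu_1},p^{\mu_2},p^{\mu_3})$ induces an isomorphism
\begin{equation}\label{conj}
\pi_N[\lambda]\cong\pi_N[(\lambda_{ij}+\mu_i-\mu_j)],
\end{equation}
which carries $T_{ij}(r)$ to $T_{ij}(r+\mu_i-\mu_j)$.

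\begin{lem}\label{exchange}
Let $u(a)=1+aE_{ij}$, with $i\ne j$ and $a\in\Zp$. Let $X,X'\in M_3(\Zp)$ satisfy
$$u(a)Xu(a)^{-1}=X+aX',\qquad u(a)X'u(a)^{-1}=X'.$$
Let $W\subset\pi^{K_{N+J}}$ be a subspace killed by $T(p^rX)$, and let $W'=\sum_au(a)W$. Let $Q\in\mathcal A$ be such that every $u(a)^{-1}Qu(a)$ agrees with $Q$ on $W$. Then for $d=r'-r\ge1$ we have
$$\dim QW'\ \ge\ \frac{p^d}{pd}\,\dim T(p^{r'}X')QW .$$
\end{lem}
\begin{proof}
We have $QW'=\sum_au(a)QW$, and $T(p^rX)$ kills $QW$. So we may assume that $Q=1$. Let $m=d-\lceil\log_pd\rceil$, and let $a,a'$ run over $\{0,\dots,p^m-1\}$.

The space $u(a)W$ is killed by $T(p^r(X+aX'))$. Hence the operator
$$\prod_{a'\ne a}T(p^r(X+a'X'))$$
kills $u(a')W$ for $a'\ne a$. On $u(a)W$ it acts as $\prod_{a'\ne a}T(p^r(a'-a)X')$, which is a unit times $T(p^rX')^D$, where
$$D=\sum_{a'\ne a}p^{\val(a'-a)}\le mp^m\le p^d.$$
Thus the kernel of $\bigoplus_au(a)W\to W'$ is killed componentwise by $T(p^{r'}X')$. This operator commutes with $u(a)$, so $\dim W'\ge p^m\dim T(p^{r'}X')W$.
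\end{proof}

\subsection{Filtrations}
Let $H=K_\kappa$, $g_{ij}=\exp(p^\kappa E_{ij})$ and $b_{ij}=g_{ij}-1$. Every element of $\OO[[H]]$ is uniquely a series $\sum c_\alpha b^\alpha$ in ordered monomials. Given a level $\lambda$, we give $b_{ij}$ the weight $w_{ij}=p^{-\lambda_{ij}}$ and write $w(\alpha)$ for the weight of $b^\alpha$.

We always assume that $\kappa\ge4p^{2J}+4$. Then
$$\exp\Big(p^\kappa\sum x_{ij}E_{ij}\Big)\mapsto\min(\val x_{ij}+2p^Jw_{ij})$$
is a $p$-valuation on $H$ whose graded Lie algebra is abelian. By \cite[III.2.3]{Laz} and the argument of \cite[Prop.~4.2]{ST}, for $0<s\le1$ the function
\begin{equation}\label{vs}
v_s\Big(\sum c_\alpha b^\alpha\Big)=\min_\alpha\big(\val c_\alpha+s\,w(\alpha)\big)
\end{equation}
is a valuation on $\OO[[H]]$. Its graded ring is the commutative polynomial ring over $k$ in the symbol of $\varpi$ and the symbols $X_{ij}$ of the $b_{ij}$.

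Modulo $\varpi$ the weights define a filtration $\Fil^n$, $n\in\RR$, on $\Lambda=k[[H]]$. Its graded ring is $R=k[X_{ij}]$, with $\deg X_{ij}=w_{ij}$. Put $\Fil^nM=\Fil^n\Lambda\cdot M$. If $M=\Lambda^q/\NN$, then the associated graded module is
$$\gr_\lambda M=R^q/\ini_\lambda\NN,$$
where $\ini_\lambda$ denotes initial forms, that is, terms of lowest weight.

Let $V_\lambda(\pi)\subset M_3(\bar k)$ be the support of $\gr_\lambda M$. Any other good filtration on $M$ gives the same support. Hence $V_\lambda(\pi')\subset V_\lambda(\pi)$ for every subquotient $\pi'$ of $\pi$. If $\pi\ne0$, then $\dim M/\Fil^nM$ is asymptotic to a positive multiple of $n^{\delta(\pi)}$, where $\delta(\pi)=\dim V_\lambda(\pi)$ is independent of $\lambda$ and $\kappa$. For $\lambda=0$, the usual multiplicity of $\gr_0M$ is a positive integer, and multiplicities in a fixed dimension are additive in exact sequences. See \cite{LvO} for these facts about good filtrations.

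\begin{lem}\label{compare}
Let $N$ be large and let $n=p^{N-\kappa}$.
\begin{itemize}
\item[(i)] If $\lambda$ is integral, then $\dim M/\Fil^nM\le\dim\pi_N[\lambda]\le\dim M/\Fil^{9n}M$.
\item[(ii)] Let $\lambda^+\ge\lambda$ be integral and let $i\ne j$. The rank of $T_{ij}(r)$ on $\pi_N[\lambda^+]$ is at least the rank of $X_{ij}^{np^r}$ on $\gr_\lambda M/(\gr_\lambda M)_{\ge n}$.
\end{itemize}
\end{lem}
\begin{proof}
The dual of $\pi_N[\lambda]$ is $M/IM$, where $I$ is the right ideal generated by the $b_{ij}^{n/w_{ij}}$. These elements have weight $n$, and every monomial of weight at least $9n$ is divisible by one of their symbols. So $\Fil^{9n}\Lambda\subset I\subset\Fil^n\Lambda$, which gives (i).

In (ii), $M/\Fil^nM$ is a quotient of the dual of $\pi_N[\lambda^+]$, and the transpose of $T_{ij}(r)$ is a unit times $b_{ij}^{np^r}$. Ranks do not increase on passing to a quotient or to the associated graded space.
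\end{proof}

Let $\MM$ be a finitely generated graded $R$-module of dimension at most $3$. Its \emph{cycle} is $\sum m_\pp[R/\pp]$, where $\pp$ runs over the primes with $\dim R/\pp=3$ and $m_\pp$ is the length of $\MM_\pp$. We put
$$e_\lambda(\MM):=\lim_{n\to\infty}\frac{\dim\MM_{<n}}{(p^\kappa n)^3}=\sum m_\pp\,e_\lambda(R/\pp).$$

\begin{lem}\label{degen}
If $\lambda'$ is close enough to $\lambda$, then $\ini_{\lambda'}\NN=\ini_{\lambda'}\ini_\lambda\NN$. If moreover $\delta(\pi)\le3$ and $\gr_\lambda M$ has cycle $\sum m_\pp[R/\pp]$, then the cycle of $\gr_{\lambda'}M$ is the sum of the cycles of the $R/\ini_{\lambda'}\pp$, with multiplicities $m_\pp$.
\end{lem}
\begin{proof}
Choose finitely many $n_i\in\NN$ whose initial forms are a universal Gr\"obner basis of the homogeneous module $\ini_\lambda\NN$. For $\lambda'$ close to $\lambda$ we have $\ini_{\lambda'}n_i=\ini_{\lambda'}\ini_\lambda n_i$. Hence $P:=\ini_{\lambda'}\ini_\lambda\NN$ is contained in $P':=\ini_{\lambda'}\NN$.

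Let $B$ be a set of monomials forming a basis of $R^q/P$. It is also a basis of $\gr_\lambda M$, hence a topological basis of $M$. Some subset $B'\subset B$ is a basis of $R^q/P'=\gr_{\lambda'}M$, and so is also a topological basis of $M$. Thus $B'=B$ and $P'=P$.

The last assertion holds because a Gr\"obner degeneration is a flat limit, and specialization of cycles is additive.
\end{proof}

\section{Representations with nilpotent support}\label{nilp}

For $y\in\RR$ let
$$\psi(y):=\min_{r\in\ZZ}(p^{y+r}-r).$$
This function is continuous and increasing, and $\psi(y+1)=\psi(y)+1$. In particular
\begin{equation}\label{osc}
|\psi(y+a)-\psi(y)-a|\le1\qquad\text{for all }y,a\in\RR.
\end{equation}
The minimum is attained at a single $r$, except when $y$ lies in one coset $y_0+\ZZ$. There it is attained at two consecutive values, and these $y$ are exactly the points where $\psi$ is not differentiable. For $x\in\bar k$ and $\zeta\in\bar k^\times$ put
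$$\ell_y(x,\zeta):=\sum\zeta^{-r}x^{p^r},$$
the sum being over the $r$ attaining the minimum. We will see in \S\ref{banach} that this is the symbol of a logarithm.

A \emph{gauge} for $(\lambda,y)$ is a tuple of real numbers $(\gamma,\mu_1,\mu_2,\mu_3)$ such that
\begin{equation}\label{gauge}
\psi(y-\lambda_{ij})\ge\gamma+\mu_i-\mu_j\qquad\text{for all }i,j.
\end{equation}
The \emph{leading matrix} of $x\in M_3(\bar k)$ has $(i,j)$ entry $\ell_{y-\lambda_{ij}}(x_{ij},\zeta)$ if \eqref{gauge} is an equality, and $0$ otherwise.

\begin{defi}
We say that $\pi$ has \emph{nilpotent support} if the leading matrix of every $x\in V_\lambda(\pi)$ is nilpotent, for all $J$, $\kappa$, $\lambda$, $y$, $\zeta$ and all gauges.
\end{defi}

The property passes to subquotients. It is also preserved by twisting with the automorphism $\iota(g)=w_0\,{}^tg^{-1}w_0$, where $w_0$ is the antidiagonal permutation matrix. Until the end of \S\ref{length} we assume that $\pi$ has nilpotent support. We write $x^{(p)}$ for the entrywise $p$-th power of a matrix $x$.

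\begin{lem}\label{dim3}
Every $x\in V_0(\pi)$ is nilpotent, and $\delta(\pi)\le3$.
\end{lem}
\begin{proof}
Take $y=y_0$, $\gamma=\psi(y_0)$ and $\mu=0$, and put $x'=x^{(p)}$. We find that $x+\zeta x'$ is nilpotent for all $\zeta$. So $x$ is nilpotent, and the coefficients of the characteristic polynomial give
\begin{equation}\label{three}
\tr(xx')=\tr(x^2x')=\tr(xx'^2)=0.
\end{equation}

The nilpotent matrices of rank at most one form an irreducible variety of dimension $4$. The function $\tr(xx')$ is not zero on it, as one sees from $x={}^t(1,a,0)\,(a,-1,0)$ with $a\notin\Fp$. So these matrices contribute dimension at most $3$.

Suppose that $x$ is regular, so that $x'$ is regular too. Choose a basis adapted to the flags of both. Then $x$ is strictly upper triangular with $x_{12}x_{23}\ne0$. For some ordering $(i,j,l)$ of $\{1,2,3\}$, the matrix $x'$ lies in the span of $E_{ij},E_{jl},E_{il}$, with $x'_{ij}x'_{jl}\ne0$. The first equation in \eqref{three} excludes $(1,3,2)$ and $(2,1,3)$. The second excludes $(2,3,1)$ and $(3,1,2)$. In the case $(1,2,3)$ the flag of $x$ is defined over $\Fp$, so $x$ lies in one of finitely many $3$-dimensional spaces.

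In the remaining case, \eqref{three} gives $x_{13}=x'_{31}=0$. The matrices $[x,x']$, $[x^2,x']$ and $[x,x'^2]$ are then non-zero. They are respectively diagonal, strictly upper triangular and strictly lower triangular, hence linearly independent. The regular orbit is smooth of dimension $6$, with tangent vectors $[A,x]$. Since Frobenius has zero derivative, the differentials of the functions in \eqref{three} are the trace pairings of $A$ with these three matrices. So \eqref{three} defines a variety of dimension $3$ near $x$.
\end{proof}

Fix an integer $m\ge6$. For real $0\le\nu\le8m$ and $0\le t\le m$ let
$$\lambda(\nu,t):=\begin{pmatrix}-\nu-t&-20m&-20m\\0&-\nu-t&-\nu-2t\\0&-\nu&-\nu-t\end{pmatrix}.$$

\begin{lem}\label{levi}
Let $x\in V_{\lambda(\nu,t)}(\pi)$.
\begin{itemize}
\item[(i)] If $t\notin\ZZ$, then $x_{11}=x_{22}=x_{33}=0$ and $x_{23}x_{32}=0$.
\item[(ii)] Let $t\in\ZZ$. Then $x_{11}=0$. If $x_{23}=x_{32}=0$, then $x_{22}=x_{33}=0$. If $x_{32}\ne0$, then for some $a\in\Fp$ we have
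\begin{equation}\label{lines}
x_{22}=-x_{33}=a\,x_{32}^{p^t},\qquad x_{23}=-a^2x_{32}^{p^{2t}}.
\end{equation}
\end{itemize}
\end{lem}
\begin{proof}
Given $y$, put $y'=y+\nu+t$ and
$$g(y')=\psi(y'+t)+\psi(y'-t)-2\psi(y').$$
Let
$$\gamma=\psi(y')+\min\big(0,\tfrac12g(y')\big),\qquad \mu=\Big(\nu+t+3,\ 0,\ \tfrac12\big(\psi(y'-t)-\psi(y'+t)\big)\Big).$$
By \eqref{osc} and the inequality $2\nu+3t+5<20m$, \eqref{gauge} holds strictly at $(1,2)$, $(1,3)$, $(2,1)$ and $(3,1)$. It holds on the diagonal, with equality if and only if $g(y')\ge0$. It holds at $(2,3)$ and $(3,2)$, with equality if and only if $g(y')\le0$.

Let $t\notin\ZZ$. The function $g$ is continuous and periodic with mean zero. It is not differentiable at $y_0$, so it takes both signs. When $g(y')>0$ the leading matrix is diagonal, and its nilpotence gives $x_{ii}=0$. When $g(y')<0$ its nilpotence gives $x_{23}x_{32}=0$.

Let $t\in\ZZ$, so that $g=0$, and take $y'=y_0$. We have $\ell_{y'\mp t}(x,\zeta)=\zeta^{\mp t}\ell_{y'}(x^{p^{\pm t}},\zeta)$. It follows that $x_{11}=0$, and that $Z+\zeta Z^{(p)}$ is nilpotent for all $\zeta$, where
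$$Z=\begin{pmatrix}x_{22}&x_{23}^{p^{-t}}\\x_{32}^{p^t}&x_{33}\end{pmatrix}.$$
A linear space of nilpotent $2\times2$ matrices has dimension at most one. So $Z$ is proportional to $Z^{(p)}$, and is therefore a multiple of a nilpotent matrix over $\Fp$. This gives (ii).
\end{proof}

\section{A parabolic estimate}\label{parab}

In this section and the next, $C$ denotes a positive constant which depends only on $\pi$ and may change from line to line. By Lemmas \ref{compare} and \ref{dim3},
\begin{equation}\label{growth}
\dim\pi^{K_N}\le Cp^{3N}\qquad\text{for all }N\ge1.
\end{equation}
For an integer $h\ge0$, let $A(h)$ be the level with entries $-h$ at $(1,2)$ and $(1,3)$, and $0$ elsewhere.

\begin{prop}\label{saving}
For every $h\ge0$, and all $N$ large enough in terms of $h$, we have
$$\dim\pi_N[A(h)]\le C(h+1)^3\,p^{3N-h-h/20}.$$
\end{prop}

The term $h/20$ is what matters. It is enough to treat $h=20m$ with $m\ge6$, in which case $A(h)=\lambda(0,0)$. Fix $J$ and $\kappa$ suitable for all the $\lambda(\nu,t)$. For $\lambda=\lambda(\nu,t)$ put $e(\nu,t)=e_\lambda(\gr_\lambda M)$. Let $e'(\nu,t)$ be the contribution to this sum of the primes $\pp$ with $X_{32}\notin\pp$.

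\begin{lem}\label{deep}
We have $e'(\nu,m)\le Cm^2p^{-22m}$.
\end{lem}
\begin{proof}
Let $\nu_0=\lfloor\nu\rfloor$, and let $\rho$ be the rank of $T_{32}(-\nu_0-2)$ on $\pi_N[\lambda(\nu_0,m)]$. We apply Lemma \ref{compare} (ii) with $\lambda=\lambda(\nu,m)$. The relevant power of $X_{32}$ has weight at most $n/2$. It is injective on the quotient of $\gr_\lambda M$ by its $X_{32}$-power torsion, and $e_\lambda$ of this quotient is $e'(\nu,m)$. Hence
$$\rho\ge\big(e'(\nu,m)/8+o(1)\big)p^{3N}\qquad\text{as }N\to\infty.$$

Put $\sigma=-\nu_0-m$, and apply \eqref{conj} with $\mu=(\nu_0+2m,m,0)$. We obtain $W=\pi_N[\lambda']$, where
$$\lambda'=\begin{pmatrix}\sigma&\sigma-18m+2\nu_0&\sigma-17m+2\nu_0\\\sigma&\sigma&\sigma\\\sigma-m&\sigma&\sigma\end{pmatrix}.$$
So $W\subset\pi^{K_{N+\sigma}}$. With $P=T_{32}(\sigma-3)$ we have $\dim P^2W\ge\dim P^pW=\rho$.

We apply Lemma \ref{exchange} twice, with $r'=\sigma-3$. First take
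$$u(a)=1+aE_{31},\quad X=E_{12},\quad X'=E_{32},\quad r=\sigma-18m+2\nu_0,\quad Q=P.$$
The resulting space is still killed by $T_{31}(\sigma-m)$. Then take
$$u(a)=1+aE_{12},\quad X=E_{31},\quad X'=-E_{32},\quad r=\sigma-m,\quad Q=1.$$
All the translates lie in $\pi^{K_{N+\sigma}}$. By \eqref{growth} we get
$$m^{-2}p^{19m-2\nu_0}\rho\le Cp^{3N-3\nu_0-3m},$$
and the lemma follows.
\end{proof}

\begin{lem}\label{walk}
We have $e'(\nu,0)=p^m\,e'(\nu,m)$.
\end{lem}
\begin{proof}
We compare $t$ with a nearby $t'$ by means of Lemma \ref{degen}. Only the weights of the four variables $X_{11},X_{22},X_{33},X_{23}$ depend on $t$, and they increase with $t$. Let $\pp$ be a prime occurring in the cycle at $t$, and let $\ini\pp$ be its initial ideal at $t'$. If $X_{32}\in\pp$, then $X_{32}\in\ini\pp$, and $\pp$ contributes to $e'$ at neither point. So let $X_{32}\notin\pp$.

If $t\notin\ZZ$, then $\pp$ contains the four variables, by Lemma \ref{levi} (i). So $\ini\pp=\pp$ and its contribution is unchanged. Thus $e'(\nu,\cdot)$ is constant between consecutive integers.

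Let $t\in\ZZ$. By Lemma \ref{levi} (ii), $\pp$ is generated by $X_{11}$, by the equations \eqref{lines} for some $a\in\Fp$, and by a homogeneous prime $\pp_0$ in the other five variables.
\begin{itemize}
\item If $t'<t$, then $\ini\pp$ contains the four variables and $\pp_0$. It is generated by them, by comparison of Hilbert functions. The contribution is unchanged.
\item If $t'>t$ and $a=0$, then $\ini\pp=\pp$ and the contribution is unchanged.
\item If $t'>t$ and $a\ne0$, then $\ini\pp$ contains $X_{32}^{p^t}$ and contributes nothing.
\end{itemize}

Now let $u=1+p^tE_{32}$. Conjugation by $u$ fixes $E_{11},E_{12},E_{31},E_{32}$, and acts on the other matrix units by
\begin{gather*}
E_{22}\mapsto E_{22}+p^tE_{32},\qquad E_{33}\mapsto E_{33}-p^tE_{32},\qquad E_{21}\mapsto E_{21}+p^tE_{31},\\
E_{13}\mapsto E_{13}-p^tE_{12},\qquad E_{23}\mapsto E_{23}+p^t(E_{33}-E_{22})-p^{2t}E_{32}.
\end{gather*}
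So it preserves the filtration of $\Lambda$ attached to $\lambda(\nu,t)$, and $u$ acts semilinearly on the graded module. The induced automorphism of $R$ fixes $X_{32}$ and sends $X_{22}$ to $X_{22}+X_{32}^{p^t}$. It permutes the $p$ values of $a$ cyclically, so they contribute equally to $e'(\nu,t)$.

Hence at each integer the function $e'(\nu,\cdot)$ is continuous on the left and is divided by $p$ on the right.
\end{proof}

\begin{proof}[Proof of Proposition \ref{saving}]
We now vary $\nu$, keeping $t=0$. When $\nu$ increases by $\epsilon$, the weights of $X_{11},X_{22},X_{33},X_{23},X_{32}$ are multiplied by $p^\epsilon$ and the other weights are unchanged. In particular $e(\nu,0)$ is continuous in $\nu$.

Apply Lemma \ref{degen} for small $\epsilon>0$. A prime containing $X_{23}$ and $X_{32}$ contains all five variables, by Lemma \ref{levi} (ii), so its contribution to $e$ is unchanged. The contribution of any other prime is multiplied by at least $p^{-3\epsilon}$. These other primes contribute at most $2e'(\nu,0)$ in total, since the permutation matrix of $(2\,3)$ preserves $\lambda(\nu,0)$ and exchanges $X_{23}$ with $X_{32}$. Lemmas \ref{deep} and \ref{walk} therefore give
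$$e(\nu+\epsilon,0)\ge e(\nu,0)-C\epsilon\,m^2p^{-21m}$$
for all sufficiently small $\epsilon>0$. By continuity,
$$e(0,0)\le e(8m,0)+Cm^3p^{-21m}.$$

By \eqref{conj} with $\mu=(8m,0,0)$, the space $\pi_N[\lambda(8m,0)]$ embeds in $\pi^{K_{N-8m}}$. So $e(8m,0)\le Cp^{-24m}$, by \eqref{growth} and Lemma \ref{compare} (i). Finally, the same lemma gives $\dim\pi_N[A(20m)]\le(9^3e(0,0)+o(1))p^{3N}$.
\end{proof}

We will use the proposition in the following form. Let $c$ be a positive multiple of $10$ and let $\xi=c/10$. Let $\lambda^c$ be the level with entry $-2c$ at $(1,3)$ and $0$ elsewhere.

\begin{cor}\label{leak}
If $N$ is large enough in terms of $c$, then the kernel of the operator $T_{12}(-\xi)T_{23}(-\xi)$ on $\pi_N[\lambda^c]$ has dimension at most $Cc^4p^{3N-2c-\xi/20}$.
\end{cor}
\begin{proof}
It is enough to bound the kernel of each factor. By twisting with $\iota$, it is enough to treat $T_{12}(-\xi)$. For $\xi\le h\le2c$, let $W_h$ be the kernel of $T_{12}(-h)$ on $\pi_N[\lambda^c]$. Then $W_h\subset\pi_N[A(h)]$, and
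$$\dim W_\xi=\dim W_{2c}+\sum_{\xi\le h<2c}\dim T_{12}(-h-1)W_h .$$

The space $\pi_N[A(h)]$ is stable under $u(a)=1+aE_{32}$. Apply Lemma \ref{exchange} to $W_h$ with $X=E_{13}$, $X'=-E_{12}$, $r=-2c$, $r'=-h-1$ and $Q=1$. Together with Proposition \ref{saving} this gives
$$\dim T_{12}(-h-1)W_h\le Cc\,p^{h-2c}\dim\pi_N[A(h)]\le Cc^4p^{3N-2c-h/20}.$$
(For $h=2c-1$ the first inequality is trivial.) We sum over $h$, and bound $\dim W_{2c}$ by Proposition \ref{saving}.
\end{proof}

\section{Finite length}\label{length}

We prove Theorem \ref{I4}. Let $\delta=\delta(\pi)$. Part (i) is clear if $\pi$ is finite dimensional. So assume that $\delta\in\{1,2,3\}$, and suppose that $\delta(\tau_i)<\delta$ for all $i$.

\begin{lem}\label{scale}
There are arbitrarily large $N$ for which some $\tau=\tau_i$ has the following two properties, with $C$ independent of $N$, $\tau$ and $c$:
\begin{itemize}
\item[(a)] the rank of $T_{13}(-1)$ on $\tau^{K_N}$ is at least $C^{-1}p^{\delta N}$;
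\item[(b)] $\dim\tau^{K_{N+c}}\le Cp^{\delta N+(\delta-1)c}$ for all integers $c\ge0$.
\end{itemize}
\end{lem}
\begin{proof}
We use the level $0$ and a fixed $\kappa$. Fix a finite filtration of $\MM=\gr_0M$ by graded submodules whose successive quotients $\mathcal P_l$ are shifts of rings $R/\pp_l$, with $\pp_l$ prime. The module $\gr_0\tau^\vee$ is a quotient of $\MM$, so it has a filtration with quotients $\mathcal P_l/I_l$.

If $\dim\mathcal P_l=\delta$, then $I_l\ne0$. For each such $l$ consider the least degree of a non-zero element of $I_l$, and let $\beta$ be the largest of these degrees. Every $\pi^{K_N}$ is contained in $\tau_i$ for large $i$. So, in any fixed range of degrees, $\gr_0\tau_i^\vee$ agrees with $\MM$ for large $i$. Hence $\beta\to\infty$ as $i\to\infty$. Choose $N$ so that $n=p^{N-\kappa}$ satisfies $n\le\beta<pn$.

For some $l$ with $\dim\mathcal P_l=\delta$, the module $I_l$ vanishes in degrees less than $n$. Since $\delta>0$ and $V_0(\pi)$ consists of nilpotent matrices, some off-diagonal variable does not lie in $\pp_l$. Its $(n/p)$-th power has rank at least $\dim(\mathcal P_l)_{<n/2}\ge C^{-1}n^\delta$ on $\mathcal P_l/(\mathcal P_l)_{\ge n}$. Lemma \ref{compare} (ii) and conjugation by a permutation matrix give (a).

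Let $n'\ge n$. If $\dim\mathcal P_l=\delta$, then $I_l$ contains a copy of $\mathcal P_l$ shifted by at most $\beta$. So
$$\dim(\mathcal P_l/I_l)_{<n'}\le C\beta\,n'^{\,\delta-1}.$$
The same bound clearly holds for the other $l$. Take $n'=9np^c$ and apply Lemma \ref{compare} (i) to obtain (b).
\end{proof}

We now fix a large integer $c$, and then take $N$ and $\tau$ as in Lemma \ref{scale}, with $N$ large in terms of $c$. We will contradict (b).

\subsection{Dimension at most two}
Let $W$ be the translate of $\tau^{K_N}$ by $\diag(p^c,1,1)$. It lies in $\tau^{K_{N+c}}$ and is killed by $T_{23}(0)$ and $T_{33}(0)$. With $P=T_{13}(c-2)$, property (a) gives $\dim P^2W\ge C^{-1}p^{\delta N}$.

Apply Lemma \ref{exchange} twice, with $X'=E_{13}$, $r=0$ and $r'=c-2$. First take $u(a)=1+aE_{12}$, $X=E_{23}$ and $Q=P$. The resulting space is still killed by $T_{33}(0)$. Then take $u(a)=1+aE_{13}$, $X=E_{33}$ and $Q=1$. We obtain
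$$\dim\tau^{K_{N+c}}\ge C^{-1}c^{-2}p^{\delta N+2c}.$$
If $\delta\le2$ and $c$ is large, this contradicts (b).

\subsection{Dimension three}
Let $c$ be a multiple of $10$ and let $\xi=c/10$. The $p^{2c}$-th power of $T_{13}(-2c)$ kills $\tau^{K_N}$. So (a) implies that
$$\dim\tau_N[\lambda^c]\ge C^{-1}p^{3N-2c}.$$
By Corollary \ref{leak}, if $c$ is large then the rank of $T_{12}(-\xi)T_{23}(-\xi)$ on $\tau_N[\lambda^c]$ is also at least $C^{-1}p^{3N-2c}$.

Apply \eqref{conj} with $\mu=(c,0,-c)$. We obtain
$$W_0=\tau_N\left[\begin{pmatrix}0&c&0\\-c&0&c\\-2c&-c&0\end{pmatrix}\right]\subset\tau^{K_{N+c}}.$$
Put $r'=c-\xi-1$, $P=T_{12}(r')$ and $P'=T_{23}(r')$. Then
$$\dim P^2P'^2W_0\ge C^{-1}p^{3N-2c}.$$

We apply Lemma \ref{exchange} four times with this $r'$. In step $i$ we put $W_i=\sum_au(a)W_{i-1}$, with the following data.
$$\begin{array}{c|c|c|c|c|c|l}
i&u(a)&X&X'&r&Q&W_i\text{ is killed by}\\\hline
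1&1+aE_{13}&E_{21}&-E_{23}&-c&P^2P'&T_{11}(0),\ T_{33}(0),\ T_{13}(0)\\
2&1+aE_{12}&E_{11}&-E_{12}&0&PP'&T_{33}(0),\ T_{13}(0)\\
3&1+aE_{23}&E_{33}&E_{23}&0&P&T_{13}(0)\\
4&1+aE_{32}&E_{13}&-E_{12}&0&1&
\end{array}$$
The last column holds because these operators kill $W_{i-1}$, and the $\Zp$-span of the corresponding matrix units is stable under conjugation by $u(a)$. In the first three steps, conjugation by $u(a)$ changes $P$ and $P'$ by multiples of $T_{13}(0)$, so the hypothesis on $Q$ is satisfied.

The four values of $r'-r$ add up to $5c-4\xi-4$, and $W_4\subset\tau^{K_{N+c}}$. Hence
$$\dim\tau^{K_{N+c}}\ge C^{-1}c^{-4}p^{5c-4\xi}\,p^{3N-2c}=C^{-1}c^{-4}p^{3N+13c/5}.$$
For large $c$ this contradicts (b). Part (i) of Theorem \ref{I4} is proved.

\subsection{Chain conditions}
Since $M$ is a noetherian $\Lambda$-module, descending chains of subrepresentations of $\pi$ are stationary. Suppose that $\tau_1\subsetneq\tau_2\subsetneq\cdots$ is an infinite ascending chain, with union $\pi'$.

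Attach to $\pi'/\tau_i$ the pair consisting of its dimension and its multiplicity. These pairs are non-increasing in the lexicographic order, so they are eventually constant. After dividing by some $\tau_i$, we may assume that they all equal the pair attached to $\pi'$. The representation $\pi'$ has nilpotent support, so $\delta(\tau_i)=\delta(\pi')$ for large $i$, by (i). This contradicts the additivity of multiplicities, and proves Theorem \ref{I4} (ii).\qed

\section{Banach space representations}\label{banach}

Let $S=\OO[[z_1,\dots,z_h]]$, with $h\ge0$. Let $\wM$ be an $\OO$-torsion free, finitely generated $S[[K]]$-module such that $\wM/(\varpi,z_1,\dots,z_h)\wM\cong\pi^\vee$. Fix $J$, $\kappa$ and $\lambda$, and a presentation $\wM=S[[H]]^q/\NN$.

For $\theta>0$, extend the valuation \eqref{vs} to $S[[H]]$ by giving each $z_i$ the weight $\theta$. Let $D$ be the completion of $S[[H]][1/p]$. Its graded ring is $k[\varpi^{\pm1}][Z_i,X_{ij}]$, where $Z_i$ is the symbol of $z_i$. Let $\wM_D$ be the quotient of $D^q$ by the closure of $\NN[1/p]$. Let $\overline\NN$ be the image of $\NN$ modulo $\varpi$. The next lemma is a form of results in \cite{ST} and \cite{Sor1}.

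\begin{lem}\label{flat}
If $s$ is small enough in terms of $\lambda$ and $\theta$, then the symbol of every non-zero element of the closure of $\NN[1/p]$ lies in $k[\varpi^{\pm1}]\otimes\ini\overline\NN$.
\end{lem}
\begin{proof}
Choose finitely many $n_i\in\NN$ such that the initial forms of their reductions generate $\ini\overline\NN$. For small $s$, the symbol of $n_i$ is $\ini\bar n_i$.

Let $n\in\NN$. We can write $\bar n=\sum\bar a_i\bar n_i$, with no term of smaller weight than $\bar n$. Lift the $\bar a_i$ using Teichm\"uller coefficients. Then $v_s(a_in_i)\ge v_s(n)$. Moreover $n-\sum a_in_i\in\varpi\NN$, since $\wM$ is torsion free. Iterating, we obtain $n=\sum a'_in_i$ with $v_s(a'_in_i)\ge v_s(n)$. This proves the claim for $\NN$, and hence for the closure of $\NN[1/p]$.
\end{proof}

For $l=1,2,3$, let $\chi_l$ denote the sum of the principal $l\times l$ minors of a matrix. Let $\Delta_l\in U(\mathfrak{gl}_3)$ be the symmetrization of $\chi_l((E_{ij}))$. Since $p^\kappa E_{ij}=\log g_{ij}$, it defines a central element of $D$.

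\begin{prop}\label{casimir}
Suppose that there are an ideal $I\subset S$ killing $\wM$, power series $f_1,f_2,f_3\in L[[z_1,\dots,z_h]]$ converging on the open unit polydisc, and a constant $C_0$, such that:
\begin{itemize}
\item[(H1)] $\Delta_l-f_l$ kills $\wM_D$, for all choices of the parameters;
\item[(H2)] $|f_l(z)|\le C_0\epsilon^{-l}$ whenever $0<\epsilon\le1$ and $z\in\overline{\mathbb Q}_p^{\,h}$ is a zero of $I$ with $\val z_i\ge\epsilon$ for all $i$.
\end{itemize}
Then $\pi$ has nilpotent support.
\end{prop}
\begin{proof}
Fix $\lambda$, $y$, a gauge $(\gamma,\mu)$ and $l$. Replacing $(y,\gamma)$ by $(y-1,\gamma-1)$ changes the leading matrices only by a Frobenius twist, a scalar and a change of $\zeta$. So we may let $y\to-\infty$ in integer steps, keeping $\gamma-y$ and $\mu$ fixed. Put $s=p^y$.

From the series for $\log(1+b_{ij})$ we see that, for small $s$,
$$v_s(\log g_{ij})=\psi(y-\lambda_{ij}),$$
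and that the symbol of $\log g_{ij}$ is $\ell_{y-\lambda_{ij}}(X_{ij},\bar p)$. Here $\bar p$ is the symbol of $p$.

Put $\Delta=p^{\kappa l}\Delta_l$ and $f=p^{\kappa l}f_l$. Then $\Delta$ is $\chi_l((\log g_{ij}))$, with the factors in some fixed order, plus a fixed polynomial of degree less than $l$ in the $\log g_{ij}$. By \eqref{gauge}, every term of $\chi_l((\log g_{ij}))$ has valuation at least $l\gamma$. The remaining terms have valuation at least $(l-1)\gamma-O(1)$, which exceeds $l\gamma$ when $s$ is small. Thus $v_s(\Delta)\ge l\gamma$, and the class of $\Delta$ in degree $l\gamma$ is $\chi_l(Y)$. Here $Y$ is the leading matrix of $(X_{ij})$, with $\zeta=\bar p$.

Let $\epsilon\in[s\theta/2,s\theta]$ be rational. By (H2), on the zeros of $I$ with all $\val z_i\ge\epsilon$ we have
$$\val f\ge l(y+\log_p\theta)-O(1).$$
We fix $\theta$, independently of $s$, so that the right hand side is at least $l\gamma+2$. We then take $s$ so small that $s\theta\le1$ and Lemma \ref{flat} applies.

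On an affinoid algebra the supremum seminorm is the spectral seminorm. So some power $f^a$ is congruent modulo $I$ to a function $\tilde f$ on the polydisc $\val z_i\ge\epsilon$ whose Gauss valuation is at least $a(l\gamma+1)$. As $s\theta\ge\epsilon$, we have $\tilde f\in D$ and $v_s(\tilde f)>al\gamma$.

By (H1), the element $\Delta^a-\tilde f$ kills $\wM_D$. Its class in degree $al\gamma$ is $\chi_l(Y)^a$. By Lemma \ref{flat}, the product of $\chi_l(Y)^a$ with each basis vector lies in $k[\varpi^{\pm1}]\otimes\ini\overline\NN$. Setting $Z_i=0$ maps $\ini\overline\NN$ into the module of relations of $\gr_\lambda\pi^\vee$. So $\chi_l(Y)^a$ kills $k[\varpi^{\pm1}]\otimes\gr_\lambda\pi^\vee$.

We may specialize the indeterminate $\varpi$ so that $\bar p$ becomes any given $\zeta\in\bar k^\times$. Hence $\chi_l$ vanishes on the leading matrix of every point of $V_\lambda(\pi)$, for $l=1,2,3$.
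\end{proof}

\begin{proof}[Proof of Theorem \ref{I1}]
Take $h=0$, $\wM=\Hom_\OO(\Theta,\OO)$ and $\pi=\Theta\otimes_\OO k$. By \cite[Thm.~7.1]{ST}, the dual of the space of locally analytic vectors of $\Pi$ is $D(H,L)\otimes_{\OO[[H]]}\wM$, where $D(H,L)$ is the distribution algebra. So $\Delta_l$ acts on this module by a scalar $f_l$. The map $\OO[[H]]\to D$ extends to $D(H,L)$, so (H1) holds, and (H2) is trivial. The theorem follows from Proposition \ref{casimir} and Theorem \ref{I4}.
\end{proof}

\section{Hecke eigenspaces}\label{global}

Let $F$ be a CM field which is unramified over its maximal totally real subfield $F^+$ at all finite places, and in which the places of $F^+$ above $p$ split. Let $\mathbb G$ be a unitary group in three variables for $F/F^+$, compact at infinity. Let $v\mid p$ be a place with $F^+_v=\Qp$. A place $\tilde v$ of $F$ above $v$ identifies $\mathbb G(F^+_v)$ with $G$.

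For a compact open subgroup $U^v$ of $\mathbb G(\mathbb A_{F^+}^{\infty,v})$, let $S(U^v,A)$ be the space of continuous $A$-valued functions on $\mathbb G(F^+)\backslash\mathbb G(\mathbb A^\infty_{F^+})/U^v$. Let $\TT$ be the completed Hecke algebra acting on $S(U^v,\OO)$, generated by the spherical operators at the split places outside a finite set of bad places. Let $\mm$ be a maximal ideal of $\TT$ such that $\bar r_\mm$ is absolutely irreducible. After enlarging $L$, we may assume that $\TT/\mm=k$. Put
$$\wM=\Hom_\OO(S(U^v,\OO)_\mm,\OO).$$
Then $\wM/\mm\wM$ is dual to $\pi=S(U^v,k)[\mm]$. We use the following standard facts; see \cite{Gue}, \cite[\S2]{CEGGPS} and \cite[\S9]{DPS}.
\begin{itemize}
\item $\wM$ is finite free over $\OO[[H]]$.
\item $\TT_\mm$ is noetherian, and $\bar r_\mm$ lifts to a continuous representation $r:\Gal_F\to\GL_3(\TT_\mm)$ which interpolates the Galois representations of classical forms.
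\item Let $V$ be an irreducible algebraic representation of $\GL_3$ over $L$. Then $\TT_\mm$ acts semisimply on $V\otimes_{\OO[[H]]}\wM$. For each system of eigenvalues $x$ occurring there, $r_x$ is de Rham at $\tilde v$. Up to a normalization independent of $V$, its Hodge--Tate weights are the highest weight of $V$ shifted by $(2,1,0)$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{I2}]
Write $\TT_\mm=S/I$. We verify the hypotheses of Proposition \ref{casimir}.

By the Harish-Chandra isomorphism, there is a symmetric polynomial $P_l$ of degree at most $l$ with the following property: for $V$ and $x$ as above, $\Delta_l$ acts on $V\otimes_{\OO[[H]]}\wM$ by the value of $P_l$ at the Hodge--Tate weights of $r_x$. The coefficients of the Sen polynomial of $r$ at $\tilde v$ are analytic functions on the rigid generic fibre of $\TT_\mm$; see \cite{Sen,BC}. So $P_l$, evaluated at the Sen weights, is an analytic function. We extend it to a function $f_l$ on the open polydisc, which is a Stein space.

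Let $F_0/\Qp$ be a finite extension on whose Galois group $\bar r_\mm$ is trivial. If $z$ is as in (H2), then $\val(r_z(g)-1)\ge\epsilon\val\varpi$ for all $g\in\Gal_{F_0}$. So (H2) follows from Proposition \ref{sen}.

For (H1) we argue as in \cite{DPS}. The $z_i$ act on $\wM$ by $\OO[[H]]$-linear maps, which are nilpotent modulo the maximal ideal of $\OO[[H]]$. So $f_l$ converges to an endomorphism of the finite free $D(H,L)$-module $D(H,L)\otimes_{\OO[[H]]}\wM$. Thus $\Delta_l-f_l$ is given by a matrix with entries in $D(H,L)$.

By semisimplicity and the choice of $f_l$, these entries act by zero on every $V$. Polynomial functions are dense in the locally analytic functions on $H$, so the entries vanish. The natural map $D(H,L)\otimes_{\OO[[H]]}\wM\to\wM_D$ is continuous and commutes with the $z_i$, and its image generates $\wM_D$. This gives (H1).

Hence $\pi$ has nilpotent support, and Theorem \ref{I4} applies.
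\end{proof}

\begin{proof}[Proof of Corollary \ref{I3}]
The representation $S(U^v,L/\OO)_\mm$ is the union of its $\mm^a$-torsion subrepresentations. As the maximal ideal of $\TT_\mm$ is finitely generated, each of them has a finite filtration whose graded pieces embed in finite direct sums of copies of $S(U^v,k)[\mm]$.
\end{proof}

\appendix
\section{A bound for Sen weights}

The following is the method of Tate and Sen, with attention paid to the constants.

\begin{prop}\label{sen}
Let $F_0/\Qp$ be a finite extension. There is a constant $C$ with the following property. Let $E/\Qp$ be finite, let $0<\epsilon\le1$, and let $\rho:\Gal_{F_0}\to\GL_3(\OO_E)$ be continuous with $\val(\rho(g)-1)\ge\epsilon$ for all $g$. Then the Sen weights of $\rho$ have absolute value at most $C/\epsilon$.
\end{prop}
\begin{proof}
Let $F_n=F_0(\mu_{p^n})$, let $F_\infty$ be their union, and let $\widehat F$ be its completion. Let $\mathbf E$ be the field of norms, and let $\widetilde{\mathbf E}$ be its completed perfection, with Frobenius $\varphi$. For some $\eta>0$, the rings of integers of $\widetilde{\mathbf E}$ and $\widehat F$ are equivariantly isomorphic modulo elements of valuation at least $\eta$. For large $n$, this isomorphism maps $\varphi^{-n}(\OO_{\mathbf E})$ into the image of $\OO_{F_n}$. Fix an element $\gamma$ of infinite order in the wild inertia subgroup of $\Gal(F_\infty/F_0)$, whose fixed field contains an element with valuation in $(0,\eta/4]$.

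We claim that there is a constant $c$ such that, for large $n$, every $x\in\widehat F$ can be written as
\begin{equation}\label{TS}
x=x_1+(1-\gamma)x_2,\qquad x_1\in F_n,\qquad\val x_i\ge\val x-c/p^n.
\end{equation}
By the Tate--Sen conditions for $\widetilde{\mathbf E}$, see \cite{CC,Col}, every $x\in\widetilde{\mathbf E}$ has such a decomposition with $x_1\in\mathbf E$ and $\val x_i\ge\val x-c$. Conjugating by $\varphi^n$ gives one with $x_1\in\varphi^{-n}(\mathbf E)$ and loss $c/p^n$. Given a non-zero $x\in\widehat F$, we scale it by a $\gamma$-invariant element so that $\eta/4\le\val x\le\eta/2$. Transporting the decomposition then gives \eqref{TS} up to an error of valuation at least $\eta$. Iteration proves the claim. It extends to matrices over $E\otimes\widehat F$, with the tensor product valuation.

By Tate's theorem, the constant in the first Tate--Sen condition for $\mathbb C_p$ can be taken arbitrarily small. The averaging argument of \cite[\S3.2]{BC} therefore gives a basis of $\rho\otimes_{\Qp}\mathbb C_p$ over $E\otimes\mathbb C_p$ which is fixed by $\Gal_{F_\infty}$ and differs from the standard basis by terms of valuation at least $\epsilon/2$. The matrix $U$ of $\gamma$ in this basis has entries in $E\otimes\widehat F$, and $\val(U-1)\ge\epsilon/2$.

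Choose the least $n$ for which \eqref{TS} holds and $c/p^n\le\epsilon/8$. Then $p^n=O(1/\epsilon)$. Suppose that $U=1+U_1+U_2$, where $U_1$ has entries in $E\otimes F_n$, $\val U_1\ge\epsilon/4$ and $\val U_2\ge\beta\ge\epsilon/2$. Write $U_2=U'+(1-\gamma)V$ as in \eqref{TS}. Then
$$(1+V)^{-1}\,U\,\gamma(1+V)=1+(U_1+U')+U_2',\qquad\val U_2'\ge\beta+\epsilon/8.$$
Starting from $U_1=0$ and passing to the limit, we obtain a basis in which $U$ has entries in $E\otimes F_n$ and $\val(U-1)\ge\epsilon/4$.

The Sen weights are the eigenvalues of $\log\gamma/\log\chi_{\mathrm{cyc}}(\gamma)$ on the $E\otimes F_n$-span of this basis. Since $\gamma$ is wild, $\gamma-1$ raises valuations on $F_n$ by at least $1/[F_n:\Qp]$. So it raises valuations on the span by at least $\epsilon/C_1$, where $C_1$ depends only on $F_0$. The norm of $\log\gamma$ is therefore at most $\max_{r\ge0}p^{\,r-p^r\epsilon/C_1}=O(1/\epsilon)$.
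\end{proof}

\end{document}
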